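\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Con}{\mathscr C}
\newcommand{\G}{\mathcal G}
\newcommand{\Sing}{\mathcal S}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Net}{\mathcal N}
\newcommand{\n}{\mathsf n}
\newcommand{\tg}{\mathsf t}
\newcommand{\m}{\mathfrak m}
\newcommand{\dO}{\partial\Omega}
\newcommand{\uv}{\underline v}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
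\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Measure and rays at a rough boundary]{Measure and rays at a rough boundary: the regularity threshold for geometric control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorem of Bardos, Lebeau, and Rauch, waves are observable from any region met by all the rays of geometric optics. Burq, Dehman, and Le Rousseau extended this result to $\Con^1$ metrics and $\Con^2$ boundaries. We find how much boundary regularity it requires in the plane. It holds on every $\Con^1$ domain, for $\Con^1$ coefficients, in the geometric time, and for interior as well as boundary observation. No modulus of continuity is imposed on the normal. It fails on Lipschitz domains, in every dimension $d\geq2$. The planar counterexample is smooth except at finitely many points, near which its slope is arbitrarily small. If diffracted rays are taken into account, the positive result extends to planar Lipschitz domains that are $\Con^1$ off a closed set of zero length.
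\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A wave in a bounded domain is \emph{observable} from a region if its energy is bounded by what is recorded there during some time $T$. This property is dual to exact controllability. In smooth domains it follows from the geometric control condition of C.~Bardos, G.~Lebeau, and J.~Rauch \cite{BLR}:
\begin{center}
\emph{no ray of geometric optics avoids the region during the time $T$.}
\end{center}
The condition is essentially necessary \cite{BG}. The original proof rests on the propagation of singularities of R.~Melrose and J.~Sj\"ostrand \cite{MS}, and so on smoothness. Rays, however, make sense for very rough data. One thus wishes to know at which level of regularity they cease to govern observability.

N.~Burq \cite{Burq97} treated $\Con^2$ metrics and $\Con^3$ boundaries. N.~Burq, B.~Dehman, and J.~Le Rousseau reached $\Con^1$ metrics, first on closed manifolds \cite{BDLR0} and then with a $\Con^2$ boundary \cite{BDLR1,BDLR2}. They also proved stability under small $W^{1,\infty}$ perturbations of the metric and small $W^{2,\infty}$ perturbations of the boundary. For the Klein--Gordon equation see \cite{BenSaid}. Little room is left as far as the metric is concerned, since observability can fail for H\"older coefficients \cite{CZ}. For the boundary we know of no counterexample in the literature. Corners between regular faces are studied in \cite{Burq98,Vasy}. Multiplier methods \cite{Lions,EIMO} tolerate rough data, under geometric hypotheses that are much stronger than geometric control.

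The argument of \cite{BDLR1,BDLR2} has two steps. A semiclassical measure is shown to satisfy the transport equation of P.~G\'erard and \'E.~Leichtnam \cite{GL}, and the support of any nonnegative solution is shown to be a union of generalized bicharacteristics. Both steps use two derivatives of the boundary. They enter through the quasi-normal coordinates, the distinction between diffractive and gliding points, and the gliding vector field. None of these exists on a $\Con^1$ boundary. We prove nevertheless that
\begin{center}
\emph{in the plane, geometric control implies observability\\ on all $\Con^1$ domains, but not on all Lipschitz domains.}
\end{center}
The negative statement holds in every dimension $d\geq 2$. The positive one is proven for $d=2$ only.

\subsection{Geometric optics without curvature}
We do not flatten the boundary, and we derive the transport equation for two restricted classes of test functions only. Those that are linear in the covector are handled by Rellich's identity. Those that are independent of the covector near the glancing set are handled by an exact formula, which expresses a frequency localization of the wave at the boundary in terms of its normal derivative. In the spirit of Carleman's formulas for the Cauchy problem, it uses a kernel whose singularities are hidden in a cone outside the domain.

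The second class suffices to decompose the measure into curves, by the superposition principle of L.~Ambrosio \cite{AC}. These curves reflect correctly at transverse contacts, but they could still creep around the obstacle along a Cantor set of tangential contacts. We show that a creeping curve would follow a concave envelope of the boundary, and exclude this with the first class. The test function used there is inspired by the proof in \cite{BG} that diffractive points carry no mass; see also \cite[Section 7]{BDLR2}.

\subsection{An interferometer}
A Lipschitz boundary can carry, near a single point, a small diffraction grating for each wavelength in a sequence. A similar lacunary arrangement of periodic coefficients is used in \cite{CZ}. A shallow grating barely deflects rays, but it moves a small amplitude from one beam to another. With suitable phases, finitely many such transfers add up to a complete one, as in the Pendell\"osung effect of crystal optics. The wave is then switched away from every exit that the rays take.

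\subsection{Outline and notation}
Section~\ref{sec:geometry} defines rays and Section~\ref{sec:results} states the results. The transport equations are derived in Section~\ref{sec:transport}. A ray in the support of the measure is constructed in Section~\ref{sec:ray}, and observability follows in Section~\ref{sec:obs}. The counterexample is given in Section~\ref{sec:trapped}. Appendix~\ref{sec:kernel} contains the construction of the kernel.

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, $\langle y\rangle=(1+|y|^2)^{1/2}$, $D=-i\nabla$, and $\check a$ for the inverse Fourier transform of $a$. For semiclassical operators and measures we refer to \cite{Zworski}.

\section{Geometrical setting}\label{sec:geometry}

\subsection{Domain and wave operator}
Let $\Omega\subset\R^2$ be a bounded connected open set with Lipschitz boundary. We assume that $\dO$ is of class $\Con^1$ outside a closed set $\Sing\subset\dO$ of zero length. The main case is $\Sing=\emptyset$. Let $A$ be a $\Con^1$ field of real symmetric positive definite matrices on $\R^2$, constant outside a compact set. Set $g=A^{-1}$ and $\Lop=\dv(A\nabla\,\cdot)$. We consider the finite energy solutions of
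\begin{equation}\label{eq:wave}
\partial_t^2u=\Lop u\ \text{ in }\R\times\Omega,\qquad u=0\ \text{ on }\R\times\dO .
\end{equation}
Their energy $\mathcal E(u)=\frac12\int_\Omega(|\partial_tu|^2+A\nabla u\cdot\nabla\bar u)\,dx$ is constant. Set
\[
|\xi|_x^2=A(x)\xi\cdot\xi,\qquad p=\tfrac12|\xi|_x^2,\qquad H=A\xi\cdot\nabla_x-\nabla_xp\cdot\nabla_\xi .
\]
The Hamiltonian vector field $H$ is merely continuous.

\subsection{The cotangent bundle at the boundary}
On $\dO\setminus\Sing$ choose a continuous $g$-orthonormal frame $(\tg,\n)$, with $\tg$ tangent and $\n$ pointing inward, and set $\n^*=g\n$. A covector $\xi$ has components $\eta=\xi\cdot\tg$ and $\zeta=\xi\cdot\n$. The \emph{glancing set} is
\[
\G=\G^+\cup\G^-,\qquad \G^\pm=\{(x,\xi);\ x\in\dO\setminus\Sing,\ \eta=\pm1,\ \zeta=0\}.
\]
The \emph{hyperbolic set} $\mathcal H$ consists of the points $\varrho=(t,x,\eta)$ with $x\in\dO\setminus\Sing$ and $|\eta|<1$. For such a point, set $\zeta_\eta=(1-\eta^2)^{1/2}$ and let $\varrho^\pm$ be the points above $(t,x)$ with components $(\eta,\pm\zeta_\eta)$. On $\dO$ we use the measure $d\m=(\det A)^{1/2}ds$, where $s$ is the $g$-arclength.

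\subsection{Rays}
We use the law of elastic contact from nonsmooth mechanics; see \cite{Schatzman}.

\begin{definition}\label{def:ray}
A \emph{ray} is a Lipschitz curve $x(t)\in\overline\Omega$, defined on an open interval, with $g(\dot x,\dot x)=1$ a.e., such that $\xi=g\dot x$ satisfies
\begin{equation}\label{eq:ray}
d\xi=-\nabla_xp(x,\xi)\,dt+\n^*(x)\,d\Lambda\quad\text{on }\{t;\ x(t)\notin\Sing\}.
\end{equation}
Here $\Lambda$ is a nonnegative Radon measure carried by $\{t;\ x(t)\in\dO\}$. It is called the \emph{reaction}.
\end{definition}

A ray is thus a geodesic in $\Omega$, and it is reflected specularly at transverse contacts. The boundary can push it but cannot pull it. At a point of $\Sing$ it may be diffracted in any direction.

\begin{remark}
If $\dO$ is $\Con^2$, rays obey the usual laws at a tangential contact $t_0$. Let $z$ be a defining function and let $c$ be the value of $H^2z$ at the contact. If $c>0$, then $z(t)$ is strictly convex near $t_0$ and there is no reaction. If $c\leq0$, then $\dot z^2/2-cz$ has derivative $\dot z(H^2z-c)$, which gives $\dot z=o(t-t_0)$ as in \cite[Section 5]{BDLR2}. The derivative of $(x,\xi)$ at $t_0$ is then the gliding vector field. We do not use this remark.
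\end{remark}

\begin{definition}
Let $\omega\subset\overline\Omega$ and $\Gamma\subset\dO\setminus\Sing$ be relatively open and not both empty. The pair $(\omega,\Gamma)$ satisfies the \emph{geometric control condition in time $T_0$} if every ray defined on $(0,T_0)$ either meets $\omega$ or has a nonzero reaction on $\{t;\ x(t)\in\Gamma\}$.
\end{definition}

The second alternative holds if the ray reaches $\Gamma$ at a nondiffractive point, that is, one through which no geodesic stays in $\overline\Omega$ with the same direction.

There is also a notion of ray without diffraction on any Lipschitz domain. Let $N(x)$ be the Clarke normal cone, that is, the closed convex cone generated by the limits of inward normals at points tending to $x$.

\begin{definition}
An \emph{elastic ray} of a Euclidean Lipschitz domain $\Omega\subset\R^d$ is a unit speed curve in $\overline\Omega$ such that $\ddot x=\n(t)\Lambda$. Here $\Lambda$ is a nonnegative Radon measure carried by $\{t;\ x(t)\in\dO\}$, and $\n(t)$ is a unit vector of $N(x(t))$.
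\end{definition}

On a planar $\Con^1$ domain with $A=I$ the two notions of ray coincide.

\section{Main results and open questions}\label{sec:results}

\begin{theorem}\label{thm:obs}
Let $\Omega\subset\R^2$ and $A$ be as in Section~\ref{sec:geometry}. Suppose that $(\omega,\Gamma)$ satisfies the geometric control condition in time $T_0$. For every $T>T_0$ there exists $C$ such that all solutions of \eqref{eq:wave} satisfy
\begin{equation}\label{eq:obs}
\mathcal E(u)\leq C\int_0^T\Big(\int_\omega|\partial_tu|^2dx+\int_\Gamma|\partial_\n u|^2d\m\Big)dt .
\end{equation}
\end{theorem}

Taking $\Gamma=\emptyset$ gives interior observability and taking $\omega=\emptyset$ gives boundary observability. Exact controllability follows by the usual duality \cite{Lions}.

The next theorem shows that $\Con^1$ cannot be replaced by Lipschitz. It also shows that diffracted rays cannot be left out of Theorem~\ref{thm:obs}, even if $\Sing$ is finite.

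\begin{theorem}\label{thm:trapped}
Let $d\geq2$. There exist a bounded connected Lipschitz domain $\Omega\subset\R^d$, a relatively open set $\omega\subset\overline\Omega$, and $T_0>0$ with the following properties.
\begin{enumerate}
\item Every elastic ray defined on $(0,T_0)$ meets $\omega$.
\item There exist $h_j\to0$ and $u_j\in H^1_0(\Omega)$, vanishing in $\omega$, with
\[
\|u_j\|=1,\qquad \|(h_j^2\Delta+1)u_j\|=O(h_j^{7/6}).
\]
\item The Euclidean wave equation is not observable from $\omega$ in any time.
\end{enumerate}
If $d=2$, one can take $\dO$ smooth except at finitely many points, near which it is a graph with an arbitrarily small Lipschitz constant.
\end{theorem}

We leave the following question open:
\begin{center}
\emph{does Theorem~\ref{thm:obs} hold on all $\Con^1$ domains in dimension $d\geq3$?}
\end{center}
Our proof uses that there are only two glancing directions at each point, and that the boundary is a curve, which has one-dimensional concave envelopes. One may also ask whether a domain as in Theorem~\ref{thm:trapped} can be convex.

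\section{Transport equations at the boundary}\label{sec:transport}

\subsection{Semiclassical measures}\label{sec:measures}
Consider sequences $h\to0$ and $L=L(h)\geq1$ with $hL^2\to0$. Let $u^0=u^0(h)$ have norm one and lie in the spectral subspace of the Dirichlet operator $\sqrt{-\Lop}$ for the interval $[h^{-1}-L,h^{-1}+L]$. Set
\[
v(t)=e^{it(h^{-1}-\sqrt{-\Lop})}u^0,\qquad G=h\partial_\n v,\qquad P=-h^2\Lop-1 .
\]
By the spectral theorem, uniformly in $t$,
\begin{equation}\label{eq:v}
\|Pv\|+\|h\partial_tv\|=o(h^{1/2}),\qquad \|2ih\partial_tv-Pv\|=o(h),
\end{equation}
and $\|h\nabla v\|=O(1)$. The extension $\uv$ of $v$ by zero satisfies
\begin{equation}\label{eq:jump}
P\uv=\underline{Pv}-hG\m .
\end{equation}

We recall Rellich's identity on a Lipschitz domain. If $w\in H^1_0(\Omega)$ and $\Lop w\in L^2(\Omega)$, then $\partial_\n w\in L^2(\dO)$, and for every real $\Con^1$ vector field $X$,
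\begin{multline}\label{eq:rellich}
2\Re\int_\Omega\Lop w\;X\cdot\nabla\bar w=-\int_{\dO}X\cdot\n^*\,|\partial_\n w|^2d\m\\
+\int_\Omega\Big(\big((\dv X)A+X\cdot\nabla A\big)\nabla w\cdot\nabla\bar w-2\Re\sum_{j,k}(A\nabla w)_j\,\partial_jX^k\,\partial_k\bar w\Big).
\end{multline}
The trace property is due to Ne\v cas; see \cite[Theorem 4.24]{McLean}. The identity then follows from the divergence theorem by density of smooth functions; see \cite{CD} and \cite[Section 4]{GPS}. With $X$ transverse to $\dO$, it gives the usual bound $\int_0^1\int_{\dO}|\partial_\n u|^2\leq C\mathcal E(u)$ for solutions of \eqref{eq:wave}. In particular $G$ is bounded in $L^2_{\rm loc}(\R\times\dO)$.

After extraction of a subsequence, we have three nonnegative measures:
\begin{itemize}
\item the semiclassical measure $\mu$ of $\uv$, on $\R\times T^*\R^2$;
\item the semiclassical measure $\nu$ of $G/\sqrt2$, in the variables $(t,x,\eta)$ with $x\in\dO\setminus\Sing$;
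\item the weak limit $\bar\nu$ of $\frac12|G|^2dt\,d\m$, on $\R\times\dO$.
\end{itemize}
Time is a parameter in these definitions. The projection of $\nu$ on $(t,x)$ is at most $\bar\nu$.

Since $\|h\nabla v\|$ is bounded, the projection of $\mu$ on $(t,x)$ is the limit of $|\uv|^2$. By \eqref{eq:v} and \eqref{eq:jump}, $\mu$ is carried by $\{x\in\overline\Omega,\ |\xi|_x=1\}$. Moreover $\int h^2A\nabla v\cdot\nabla\bar v\to1$, so $h\nabla\uv$ loses no mass at infinite frequency either. Limits of quadratic expressions in $v$ and $hDv$ are therefore computed by $\mu$.

\subsection{Test functions that are linear in the covector}

\begin{lemma}\label{lem:linear}
Let $\phi(t,x)$ and the vector field $X(t,x)$ be $\Con^1$ and compactly supported, with $X=0$ near $\Sing$. Then
\begin{equation}\label{eq:linear}
\int(\partial_t+H)\phi\,d\mu=0,\qquad \int(\partial_t+H)(X\cdot\xi)\,d\mu=-\int X\cdot\n^*\,d\bar\nu .
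\end{equation}
Moreover $\mu(\{x\in\Sing\})=0$.
\end{lemma}

\begin{proof}
The first identity follows by differentiating $\int\phi|v|^2dx$ in time. For the second, apply \eqref{eq:rellich} to $hv(t)$, integrate in time, and write $h^2\Lop v=-v-2ih\partial_tv+o(h)$. After integration by parts in $x$ and $t$, the left-hand side is
\[
\iint\big((\dv X)|v|^2+2\Re(\bar v\,\partial_tX\cdot hDv)\big)+o(1).
\]
In the limit the two terms containing $\dv X$ cancel, and one obtains \eqref{eq:linear}. If $X$ does not vanish near $\Sing$, the same computation bounds the integral against $\mu$ by $C\sup|X|$, with $C$ depending only on the time support.

The projection of $\Sing$ on the $x_i$-axis is a compact null set. Choose $f\in\Con^1(\R)$ with $|f|\leq\eps$, $f'\geq0$, and $f'=1$ on this set. Take $X\cdot\xi=\phi(t)f(x_i)Hx_i$ with $\phi\geq0$. One finds $\int\phi f'(x_i)(Hx_i)^2d\mu=O(\eps)$. As $Hx_1$ and $Hx_2$ do not both vanish when $|\xi|_x=1$, the last claim follows.
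\end{proof}

\subsection{Test functions that are flat at the glancing set}
We call a smooth real function $a(t,x,\xi)$ \emph{admissible} if it is compactly supported in $t$ and $\nabla_\xi a=0$ in a neighborhood of $\R\times(\G\cup\{x\in\Sing\})$. Its values may differ on $\G^+$ and $\G^-$.

\begin{proposition}\label{prop:transport}
If $a$ is admissible, then
\begin{equation}\label{eq:transport}
\int(\partial_t+H)a\,d\mu=-\int_{\mathcal H}\frac{a(\varrho^+)-a(\varrho^-)}{2\zeta_\eta}\,d\nu(\varrho).
\end{equation}
\end{proposition}

The proof uses the following lemma, which is proven in Appendix~\ref{sec:kernel}. Set $\mathcal C_\eps=\{y\in\R^2;\ y_2<\eps|y_1|\}$, a sector wider than a half-plane.

\begin{lemma}\label{lem:kernel}
Fix $0<\delta<1$ and $R>2$. Consider the real functions $a(\eta,\zeta)\in\Con_c^\infty(B(0,R))$ that are constant on each of the two discs of radius $\delta$ centered at $(\pm1,0)$. There exist $\eps>0$ and a linear map $a\mapsto K\in\Con^\infty(\mathcal C_\eps)$ such that
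\begin{enumerate}
\item $(-\Delta-1)K=\check a$ in $\mathcal C_\eps$;
\item for each $N$, $|K|+|y||\nabla K|\leq C_N(a)|y|^{-1/4}\langle y\rangle^{-N}$, where $C_N$ is a continuous seminorm;
\item the function $k(\eta)=\int K(y_1,0)e^{-iy_1\eta}dy_1$ satisfies
\[
\Im k(\eta)=\frac{a(\eta,\zeta_\eta)-a(\eta,-\zeta_\eta)}{4\zeta_\eta}\ \text{ if }|\eta|<1,\qquad \Im k(\eta)=0\ \text{ if }|\eta|\geq1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:transport}]
By Lemma~\ref{lem:linear} we may subtract $a(t,x,0)$, and we may cut off large values of $(x,\xi)$. We thus assume that $a$ has compact support, disjoint from $\{x\in\Sing\}$.

Differentiate $(\Op^w(a)\uv,\uv)$ in time and use \eqref{eq:v} and \eqref{eq:jump}. The commutator $\frac i{2h}[P,\Op^w(a)]$ contributes $\int Ha\,d\mu$ in the limit. This is classical for smooth $A$. It extends to $\Con^1$ coefficients by approximation, because Schur's test bounds $h^{-1}[A,\Op^w(a)]$ by $C\|\nabla A\|_\infty$. Hence
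\begin{equation}\label{eq:commutator}
\int(\partial_t+H)a\,d\mu=\lim\,\Im\iint\overline G\;\Op(a)\uv\;d\m\,dt .
\end{equation}
Here we have replaced the Weyl quantization by the left one. This is legitimate, since an operator whose kernel is $O\big(h^{-2}k_0((x-x')/h)\big)$, with $k_0(y)=|y|^{-1/4}\langle y\rangle^{-N}$, has norm $O(h^{-1/2})$ from $L^2(\Omega)$ to $L^2(\dO)$, again by Schur's test.

\emph{A formula for the trace.} Fix $t$ and $x\in\dO\setminus\Sing$. Let $B_x$ be the matrix with columns $\tg(x),\n(x)$, so that $B_xB_x^T=A(x)$. Written in the components $(\eta,\zeta)$, the function $a(t,x,\cdot)$ satisfies the assumptions of Lemma~\ref{lem:kernel}, with $\delta$ and $R$ independent of $(t,x)$. Let $K_{t,x}$ be the associated kernel. It depends continuously on $(t,x)$. Set
\[
y=\frac{B_x^{-1}(x-x')}h,\qquad \Phi(x')=\frac{K_{t,x}(y)}{h^2\det B_x}.
\]
Since $\dO$ is $\Con^1$ near the support of $a$, there exists $r_0>0$ such that $y\in\mathcal C_{\eps/2}$ whenever $x'\in\overline\Omega$ and $0<|x'-x|<r_0$. We cut off $\Phi$ at distance $r_0$ from $x$, which only produces errors $O(h^\infty)$. By property (1),
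\[
\Op(a)\uv(x)=\int_\Omega\big(h^2A(x)\nabla v\cdot\nabla\Phi-v\Phi\big)dx'+O(h^\infty).
\]
Green's formula for $P$ then gives
\begin{multline}\label{eq:trace}
\Op(a)\uv(x)=-h\int_{\dO}G\Phi\,d\m+\int_\Omega(Pv)\Phi\,dx'\\
+h^2\int_\Omega\big(A(x)-A(x')\big)\nabla v\cdot\nabla\Phi\,dx'+O(h^\infty).
\end{multline}
To justify \eqref{eq:trace} despite the singularity of $\Phi$, first replace $K_{t,x}(y)$ by $K_{t,x}(y_1,y_2-\sigma)$ with $\sigma>0$, which moves the singularity out of $\overline\Omega$. Then let $\sigma\to0$. Dominated convergence applies by property (2), since $k_0$ is square integrable both in the plane and on lines.

By \eqref{eq:v} and the trace bound above, the two integrals over $\Omega$ in \eqref{eq:trace} are $o(1)$ in $L^2(\dO)$.

\emph{Passing to the limit.} For boundary points $x,x'$ with arclength coordinates $s,s'$, one has $B_x^{-1}(x-x')=(s-s')\big((1,0)+o(1)\big)$ as $s'-s\to0$, uniformly on the support of $a$. By property (2) and Schur's test, the first term in \eqref{eq:trace} is therefore
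\[
-\int h^{-1}K_{t,x}\big((s-s')/h,0\big)G(t,s')\,ds'+o(1)\quad\text{in }L^2 .
\]
This is the quantization of the symbol $-k_{t,x}(\eta)$. Its kernel can be approximated, in the norm given by Schur's test, by those of smooth compactly supported symbols. The limit in \eqref{eq:commutator} thus equals $-2\int\Im k_{t,x}(\eta)\,d\nu$, and property (3) gives \eqref{eq:transport}.
\end{proof}

\begin{corollary}\label{cor:sign}
Let $a$ be $\Con^1$, compactly supported in $(t,x)$, and zero near $\{x\in\Sing\}$. Suppose that $a(\varrho^+)\geq a(\varrho^-)$ on $\mathcal H$. Suppose also that $a=X\cdot\xi$ near $\G$, with $X$ as in Lemma~\ref{lem:linear} and $X\cdot\n^*\geq0$ on $\dO$. Then $\int(\partial_t+H)a\,d\mu\leq0$.
\end{corollary}

\begin{proof}
By density, \eqref{eq:transport} applies to $a-X\cdot\xi$. Adding \eqref{eq:linear}, one finds that the integral equals
\[
-\int_{\mathcal H}\frac{a(\varrho^+)-a(\varrho^-)}{2\zeta_\eta}\,d\nu-\Big(\int X\cdot\n^*\,d\bar\nu-\int_{\mathcal H}X\cdot\n^*\,d\nu\Big).
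\]
Both terms are nonpositive.
\end{proof}

\section{Construction of a ray in the measure support}\label{sec:ray}

This section is devoted to the following result.

\begin{proposition}\label{prop:ray}
For every $T>0$ there exists a ray on $(0,T)$ such that $(t,x(t),\xi(t))\in\supp\mu$ for a.e.\ $t$, and whose reaction gives no mass to $\{t;\ (t,x(t))\notin\supp\bar\nu\}$.
\end{proposition}

\subsection{Decomposition into curves}
We view a reflection as a motion along the chord from $\varrho^-$ to $\varrho^+$, during which time stands still. Define a measure $\mu_c$ by
\[
\int a\,d\mu_c=\int_{\mathcal H}\frac1{2\zeta_\eta}\int_{-\zeta_\eta}^{\zeta_\eta}a(t,x,\eta,\zeta)\,d\zeta\,d\nu .
\]
Let $m$ be the restriction of $\mu+\mu_c$ to $\{0<t<T\}$. It is a finite measure that gives no mass to $\{x\in\Sing\}$. It is carried by the compact set
\[
Z=[0,T]\times\big(\{x\in\overline\Omega,\ |\xi|_x=1\}\cup\{x\in\dO,\ |\xi|_x\leq1\}\big).
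\]
On $Z\cap\{x\notin\Sing\}$, set $V=\partial_t+H$ where $|\xi|_x=1$ and $V=\n^*\cdot\nabla_\xi$ where $|\xi|_x<1$. Proposition~\ref{prop:transport} says that $\int Va\,dm=0$ for every admissible $a$ that vanishes for $t\notin(0,T)$.

We now choose coordinates made of such functions. Let $\Theta=\sum\eps_j\Theta_j$, where the $\Theta_j(x,\xi)\geq0$ are smooth, compactly supported off $\G\cup\{x\in\Sing\}$, and have no other common zero. Let $\Sigma=\sum\eps_j\Sigma_j$, where the $\Sigma_j(x,\xi)\geq0$ are smooth, vanish near $\G^-\cup\{x\in\Sing\}$, are independent of $\xi$ near $\G^+$, and have no common zero on $\G^+$. The numbers $\eps_j>0$ are taken so small that both series converge in $\Con^1$. With $\chi$ smooth, positive on $(0,T)$, and zero elsewhere, set
\[
F=\chi(t)\,(1,t,x,\Theta,\Theta\xi,\Sigma)\in\R^8 .
\]
The map $F$ sends the ends $t=0$ and $t=T$ to the origin. It is injective on $Z\cap\{0<t<T,\ x\notin\Sing\}$, with a continuous inverse. One recovers $(t,x)$ smoothly from $F\neq0$, and also $\xi$ where $\Theta>0$.

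If $\Psi\in\Con^\infty_c(\R^8)$, then $\Psi\circ F-\Psi(0)$ is a $\Con^1$ limit of admissible functions. Hence $\dv(b\,F_\#m)=0$ for the bounded Borel field $b=(VF)\circ F^{-1}$. We use Ambrosio's superposition principle \cite[Section 3]{AC} in the following form:
\begin{quote}
\emph{if $b$ is a bounded Borel field on $\R^N$ and $\dv(b\rho)=0$ for a finite measure $\rho\geq0$, then for every $\ell>0$ there is a measure $\Pi$ on the absolutely continuous solutions of $\dot y=b(y)$ on $[0,\ell]$, whose image under $y\mapsto y(s)$ is $\rho$ for each $s$.}
\end{quote}
We take $\rho=F_\#m$ and $\ell>2m(Z)$.

Call an \emph{excursion} a maximal parameter interval on which $y\neq0$. For $\Pi$-a.e.\ curve, each excursion gives $(t,x,\xi)(s)\in Z$ with the following properties.
\begin{itemize}
\item The functions $t$ and $x$ are Lipschitz. For a.e.\ $s$ one has $x\notin\Sing$, $dt/ds=\mathbf 1_{\{|\xi|_x=1\}}$, and $dx/ds=(dt/ds)A\xi$.
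\item The covector $\xi$ is continuous where $x\notin\Sing$. Off $\G\cup\{x\in\Sing\}$, the curve is an integral curve of $V$.
\end{itemize}
Seen as a function of $t$, the position $x$ thus has unit speed. Away from $\Sing$ and from the glancing contacts it is a geodesic with isolated specular reflections. At a glancing contact its velocity is continuous and tangent to $\dO$.

The total increase of $t$ over all excursions of a curve has $\Pi$-integral $\ell T$, while $\Pi$ has mass $m(Z)$. This increase therefore exceeds $2T$ on a set of positive measure. Such a curve has at least three excursions. One of them begins and ends at the origin, and along it $t$ runs through all of $(0,T)$. We call it \emph{complete}.

It remains to prove \eqref{eq:ray} across the glancing contacts.

\subsection{Barriers}
Cover $\dO\setminus\Sing$ by countably many rectangles in which, after a rotation, $\Omega=\{x_2>\varphi(x_1)\}$ with $\varphi\in\Con^1$. In such a chart the equation of geodesics reads $z''=\mathcal F(x_1,z,z')$ for graphs $x_2=z(x_1)$, with $\mathcal F$ continuous.

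Let $\kappa\in\mathbb Q$ and let $I$ be an open interval with rational endpoints. Let $\beta$ be the least function on $\overline I$ such that $\beta\geq\varphi$ and $\beta-\kappa x_1^2/2$ is concave. It is $\Con^1$ in $I$, since a corner would have to touch the graph of $\varphi$ from above. We call $\beta$ a \emph{barrier} if its graph lies in the rectangle and $\mathcal F(x_1,\beta,\beta')>\kappa$ on $I$. Its \emph{bending} is the nonnegative measure $\sigma=\kappa\,dx_1-\beta''$. There are countably many barriers.

\begin{lemma}\label{lem:creep}
The following holds for $\Pi$-a.e.\ curve and every barrier $\beta$. Consider an arc of the curve that is a graph over $x_1$. Let $E\subset I$ be the set of abscissae at which this arc has a glancing contact lying on the graph of $\beta$. Then $\sigma(E)=0$.
\end{lemma}

\begin{proof}
Fix $\beta$ and a compact interval $I'\subset I$. Choose a cutoff $\phi(t,x)\geq0$ equal to $1$ near $\{0\leq t\leq T,\ x_1\in I',\ x_2=\beta(x_1)\}$ and supported close to this set. Let $\beta_r$ be a mollification of $\beta$ and set
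\[
\sigma_r=\kappa-\beta_r''\geq0,\qquad\psi=x_2-\beta_r(x_1),\qquad w=H\psi=A\nabla\psi\cdot\xi .
\]
On $\{|\xi|_x=1\}$, if $w$ is small, then $|Hx_1|$ is bounded below. With $q=Hx_2/Hx_1$ one then has
\[
Hw=(Hx_1)^2\big(\mathcal F(x_1,x_2,q)-\beta_r''\big)+O(|w|).
\]
As $\mathcal F>\kappa$ along the barrier, we can take the support of $\phi$ so thin that, for small $\theta$ and $r$,
\begin{equation}\label{eq:Hw}
Hw\geq c\,\sigma_r\quad\text{on }\supp\phi\cap\{|\xi|_x=1,\ |w|\leq2\theta\},
\end{equation}
with $c>0$ independent of $\theta$ and $r$.

Let $k$ be smooth, odd, and nondecreasing, with $|k|\leq2\theta$, $k(w)=w$ for $|w|\leq\theta$, and $k'=0$ for $|w|\geq2\theta$. Let $\chi_1$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Consider
\[
a=\phi\,\chi_1(\psi/\delta)\,k(w).
\]
At boundary points in the support of $a$ one has $0\leq\beta-\varphi\leq3\delta$ for small $r$. Since $\beta-\varphi$ is nonnegative and $\Con^1$, its derivative at these points tends to zero with $\delta$. Fix $\delta=\delta(\theta)$ small. Then, at these points and for small $r$, one has $\n\cdot\nabla\psi>0$, and $|w|<\theta/2$ on $\G$.

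Near $\G$ we thus have $a=X\cdot\xi$ with $X=\phi\chi_1A\nabla\psi$ and $X\cdot\n^*\geq0$. Moreover $w(\varrho^+)-w(\varrho^-)=2\zeta_\eta\,\n\cdot\nabla\psi$, so that $a(\varrho^+)\geq a(\varrho^-)$. Corollary~\ref{cor:sign} applies. Now
\[
(\partial_t+H)a=\phi\chi_1k'(w)Hw+\delta^{-1}\phi\chi_1'\,wk(w)+O(\theta),
\]
and the second term is nonnegative. With \eqref{eq:Hw} we obtain
\[
\int\phi\chi_1k'(w)\,\sigma_r\,d\mu\leq C\theta,
\]
where $C$ is independent of $\theta$ and $r$.

For a curve of $\Pi$, let $Y_\theta$ be the lower limit as $r\to0$ of the integral of $\phi\chi_1k'(w)\sigma_r\,dt$ along the curve. By Fatou's lemma $\int Y_\theta\,d\Pi\leq C\ell\theta$. Hence $\liminf_{\theta\to0}Y_\theta=0$ almost everywhere, along a sequence of values of $\theta$.

Consider an arc as in the statement. At points of $E$ it is tangent to the graph of $\beta$, and its velocity is continuous. There is thus an open set $O\supset E\cap I'$ above which $\phi\chi_1k'(w)=1$ along the arc, for all small $r$. Since $dt\geq c|dx_1|$, we find $Y_\theta\geq c\,\sigma(O)\geq c\,\sigma(E\cap I')$. This proves the lemma.
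\end{proof}

\subsection{Final construction}
\begin{proof}[Proof of Proposition~\ref{prop:ray}]
Consider a curve as in Lemma~\ref{lem:creep}. Near a glancing contact it is a graph $x_2=z(x_1)\geq\varphi(x_1)$. Let $\mathcal K$ be the closed set of abscissae of its glancing contacts. At points of $\mathcal K$ one has $z=\varphi$, and $z'$ is continuous and equal to $\varphi'$. Off $\mathcal K$ one has
\begin{equation}\label{eq:convex}
z''\geq\mathcal F(x_1,z,z')
\end{equation}
in the sense of distributions, since a reflection increases the slope. We claim that \eqref{eq:convex} holds across $\mathcal K$ as well.

Suppose not, and let $z_0''=z''-\mathcal F(x_1,z,z')$. Then $z_0+\delta x_1^2$ is not convex for some $\delta>0$. Convexity being a local property, it is not convex on any neighborhood of some point $x^*$, and necessarily $x^*\in\mathcal K$. Choose $\kappa\in\mathbb Q$ such that $\kappa<\mathcal F<\kappa+2\delta$ near $(x^*,\varphi(x^*),\varphi'(x^*))$. Set
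\[
\tilde z=z-\kappa x_1^2/2,\qquad\tilde\varphi=\varphi-\kappa x_1^2/2 .
\]
Near $x^*$, the function $\tilde z$ is locally convex off $\mathcal K$, and it is not convex on any neighborhood of $x^*$. There is therefore a compact interval $J$, as close to $x^*$ as we wish, on which the concave envelope $\hat z$ of $\tilde z$ is not affine.

Let $\mathcal D$ be the support of $\hat z''$ in the interior of $J$. One has $\hat z=\tilde z$ on $\mathcal D$. Moreover $\mathcal D\subset\mathcal K$. Indeed, near a point of $\mathcal D\setminus\mathcal K$ the function $\hat z-\tilde z$ would be concave, nonnegative, and zero at that point. It would vanish identically there, and $\hat z$ would be affine.

Thus $\hat z\geq\tilde\varphi$, with equality on $\mathcal D$. It follows that $\hat z$ has no corner, so that $\hat z''$ has no atom. Pick $p_1<p_2$ in $\mathcal D$ with $\hat z''\big((p_1,p_2)\big)\neq0$, and an open interval $I$ with rational endpoints such that $[p_1,p_2]\subset I\subset J$. The concave envelope of $\tilde\varphi$ on $\overline I$ lies between $\tilde\varphi$ and $\hat z$. It equals $\hat z$ on $\mathcal D\cap I$, and hence on $[p_1,p_2]$ by concavity. If $J$ is close enough to $x^*$, the function $\beta$ defined by $\kappa$ and $I$ is a barrier. Its bending charges $\mathcal D\cap[p_1,p_2]\subset E$. This contradicts Lemma~\ref{lem:creep} and proves the claim.

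Consequently $z''-\mathcal F$ is a nonnegative measure, carried by the contacts with $\dO$ and without atoms on $\mathcal K$. By the chain rule, $d\xi+\nabla_xp\,dt$ is then a measure which, on $\mathcal K$, is conormal to the graph and points upward. There the graph is tangent to $\dO$. This is \eqref{eq:ray}. Thus almost every complete excursion is a ray on $(0,T)$, and it lies in $\supp\mu$ for a.e.\ $t$.

Finally, let $X(t,x)$ be $\Con^1$ and compactly supported in $\{0<t<T,\ x\notin\Sing\}\setminus\supp\bar\nu$, with $X\cdot\n^*\geq0$ on $\dO$. Along a curve, the increment of $X\cdot\xi$ between $s=0$ and $s=\ell$ equals $\int(\partial_t+H)(X\cdot\xi)\,dt$ plus the nonnegative contribution of the reaction. The increment has zero $\Pi$-integral, because the two marginals agree. The first term has zero $\Pi$-integral by \eqref{eq:linear}. Hence $\int X\cdot\n^*d\Lambda=0$ for almost every complete excursion. Countably many such fields $X$ give the last assertion.
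\end{proof}

\section{Proof of the observability estimate}\label{sec:obs}

Here we prove Theorem~\ref{thm:obs}. Let $U(t)=e^{-it\mathcal A}$ be the unitary wave group on the complex energy space, and set $\mathcal Bu=(\partial_tu|_\omega,\partial_\n u|_\Gamma)$. Fix $T_1>T_0$. Let $\chi\in\Con_c^\infty(0,T_1)$ satisfy $0\leq\chi\leq1$ and equal $1$ on an interval of length $T_0$. The quadratic form $\int\chi\|\mathcal Bu\|_{L^2}^2dt$ defines a bounded operator $Q\geq0$, and
\[
\|U(-s)QU(s)-Q\|\leq C|s| .
\]

\emph{Narrow spectral windows.} We claim that there is $c>0$ with the following property. For every $L\geq1$ there exists $\lambda_L$ such that $Q\geq c$ on the spectral subspace of $\mathcal A$ for $[\lambda-L,\lambda+L]$, whenever $|\lambda|\geq\lambda_L$.

Suppose not. After a time translation, and a complex conjugation if needed, one obtains a sequence as in Section~\ref{sec:measures} such that $v\to0$ in $L^2((0,T_0)\times\omega)$ and $G\to0$ in $L^2((0,T_0)\times\Gamma)$. Then $\mu$ vanishes above $(0,T_0)\times\omega$ and $\bar\nu$ vanishes on $(0,T_0)\times\Gamma$. The ray given by Proposition~\ref{prop:ray} avoids $\omega$ and has no reaction on $\Gamma$. This contradicts the geometric control condition.

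\emph{Summing the windows.} Let $\theta\in\Con^\infty_c(-1,1)$ be real with $\int\theta^2=1$, and set $\theta_\lambda=\theta((\mathcal A-\lambda)/L)$. By Plancherel's formula,
\[
\int\theta_\lambda^2\,\frac{d\lambda}L=I,\qquad\int\theta_\lambda Q\theta_\lambda\,\frac{d\lambda}L=\int U(-s/L)\,Q\,U(s/L)\,\frac{|\hat\theta(s)|^2}{2\pi}\,ds .
\]
The last operator differs from $Q$ by $O(1/L)$ in norm. For $L$ large we deduce that $Q\geq c/2-Q_0$, with $Q_0$ of finite rank. This is \eqref{eq:obs} in time $T_1$, up to a compact term.

\emph{Removing the compact term.} We follow \cite{BLR}. The space $N_{T_1}$ of solutions with $\mathcal Bu=0$ on $(0,T_1)$ is finite dimensional, and it does not increase with $T_1$. Hence $N_{T_1}=N_{T_2}$ for some $T_0<T_1<T_2<T$, and this space is invariant under $U$. If it were nontrivial, it would contain a solution $e^{i\lambda t}w$, where $w$ is a Dirichlet eigenfunction with $w=0$ in $\omega$ and $\partial_\n w=0$ on $\Gamma$.

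Solutions of second order elliptic equations with real Lipschitz principal coefficients have the unique continuation property \cite[Section 17.2]{Hormander}. Applied to $w$, extended by zero across $\Gamma$ if $\omega=\emptyset$, it gives $w=0$. Thus $N_T=\{0\}$, and \eqref{eq:obs} follows by compactness. \qed

\section{A Lipschitz domain with trapped waves}\label{sec:trapped}

Here we prove Theorem~\ref{thm:trapped}. We take $d=2$ until the last paragraph.

\subsection{A shallow grating}
Set
\[
(\alpha_1,\beta_1)=(\tfrac45,\tfrac35),\quad(\alpha_2,\beta_2)=(-\tfrac35,\tfrac45),\quad d_k^\pm=(\alpha_k,\pm\beta_k),\quad K=\tfrac75 .
\]
The only elements of $\alpha_1+K\mathbb Z$ in $(-2,2)$ are $\alpha_1$ and $\alpha_2$. The next lemma is classical in grating theory; see \cite{Kirsch}.

\begin{lemma}\label{lem:grating}
Let $\eps>0$ be small, $\phi\in\R$, and $a\in\mathbb C^2$. In $\{y_2>\eps\cos(Ky_1+\phi)\}$ there is a solution of $(\Delta+1)W=0$, smooth up to the boundary and vanishing on it, of the form
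\[
W=W^{\rm pr}+W^{\rm ev},\qquad W^{\rm pr}=\sum_{k=1,2}\beta_k^{-1/2}\big(a_ke^{id_k^-\cdot y}+b_ke^{id_k^+\cdot y}\big),
\]
where $W^{\rm ev}$ and its derivatives are $O(e^{-y_2})$. One has $b=Sa$, where $S=S(\eps,\phi)$ is unitary and continuous in $\eps$. The entry $S_{22}$ is independent of $\phi$, and
\[
S_{21}(\eps,\phi)=e^{-i\phi}S_{21}(\eps,0),\qquad S_{21}(\eps,0)=i\eps\sqrt{\beta_1\beta_2}+O(\eps^2).
\]
\end{lemma}

\begin{proof}
The dependence on $\phi$ follows by translation in $y_1$, so take $\phi=0$. We seek $W$ with $e^{-i\alpha_1y_1}W$ periodic of period $2\pi/K$. Flatten the boundary by a map that is the identity for $y_2\geq1$. On $y_2=1$, impose the Dirichlet-to-Neumann condition that makes the scattered field outgoing or evanescent. This is a Fredholm problem on a period cell, smooth in $\eps$. For $\eps=0$ it is uniquely solvable by separation of variables, with $S=-I$. It is thus uniquely solvable for small $\eps$. Green's formula on a period gives $|b|=|a|$.

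For $a=(1,0)$, the derivative $\partial_\eps W$ at $\eps=0$ is the outgoing solution with boundary value
\[
-\cos(Ky_1)\,\partial_2W=i\beta_1^{1/2}\big(e^{i(\alpha_1+K)y_1}+e^{i\alpha_2y_1}\big).
\]
This gives the expansion of $S_{21}$.
\end{proof}

For each large integer $M$ we can therefore choose $\eps=O(1/M)$ such that $|S_{21}|=\sin\vartheta$ and $|S_{22}|=\cos\vartheta$, where $\vartheta=\pi/(2M)$. Fix $M$ and $\eps$, with $\eps<1/20$ as small as we wish.

\subsection{The domain}
Let $V_i=(i,0)$ for $1\leq i\leq M$. For $k=1,2$ and $i<M$, join $V_i$ to $V_{i+1}$ by a polygonal line of four segments in the upper half-plane, which leaves $V_i$ with direction $d_k^+$ and reaches $V_{i+1}$ with direction $d_k^-$. Add a segment from a point $Q_1$ to $V_1$ with direction $d_1^-$, and a segment from $V_M$ to a point $Q_2$ with direction $d_2^+$.

Choose the vertices in general position, so that no vertex lies on a segment of which it is not an endpoint and no two segments are collinear. Segments may cross. Their union $\Net$ consists of two chains,
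\[
Q_1\to V_1\to\dots\to V_M\quad(k=1),\qquad V_1\to\dots\to V_M\to Q_2\quad(k=2).
\]

Start from a smooth domain in the upper half-plane that contains $\Net\setminus\{V_1,\dots,V_M\}$ and whose boundary contains $[0,M+1]\times\{0\}$. At each vertex other than the $V_i$, remove a small smooth convex obstacle that has a flat face centered at the vertex and meets $\Net$ only there. The face is oriented so that it reflects one adjacent segment into the other. At $Q_1$ and $Q_2$ it is perpendicular to the segment. We call these faces \emph{mirrors}.

For large $j$ set $r_j=4^{-j}$ and $h_j=r_j^3$. Let $\chi_0\in\Con_c^\infty(-2,2)$ take values in $[0,1]$ and equal $1$ on $[-1,1]$. In coordinates centered at $V_i$, replace the flat boundary by the graph
\[
x_2=\sum_{j\geq j_0}\eps h_j\,\chi_0\Big(\frac{x_1-4r_j}{r_j}\Big)\cos\Big(\frac{Kx_1}{h_j}+\phi_{i,j}\Big).
\]
The phases $\phi_{i,j}$ are chosen below. The terms have disjoint supports, and the slope is at most $2\eps$ if $j_0$ is large. The resulting domain $\Omega$ is Lipschitz, and smooth except at the points $V_i$.

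\subsection{All elastic rays escape}
Consider an elastic ray contained in $\Net$. It is straight in $\Omega$ and specular at the mirrors. At $V_i$, the jump of its velocity satisfies $|[\dot x_1]|\leq2\eps[\dot x_2]\leq4\eps$. The horizontal velocities available in $\Net$ at $V_i$ belong to $\{\pm\frac45,\pm\frac35\}$, and these numbers differ by at least $\frac15$. So the horizontal velocity is preserved and the ray stays on its chain.

In particular, the ray cannot continue in $\Net$ when it reaches $V_M$ along the first chain, or $V_1$ along the second. It turns back only at $Q_1$ or $Q_2$. Its duration is thus at most twice the length of $\Net$. Fix $T_0$ larger than that.

We claim that, for some $\eta_0>0$, every elastic ray on $(0,T_0)$ meets
\[
\omega=\{x\in\overline\Omega;\ \dist(x,\Net)>\eta_0\}.
\]
Otherwise there is a sequence of elastic rays whose maximal distance to $\Net$ tends to zero. Testing their equation with a vector field transverse to $\dO$ shows that their velocities are bounded in $BV$. A subsequence converges, with velocities converging in $L^1$, to a unit speed curve in $\Net$. The conditions on $\ddot x$ used above pass to the limit: it vanishes in $\Omega$, it is normal at the mirrors, and $|\ddot x_1|\leq2\eps\ddot x_2$ near the $V_i$. This contradicts the choice of $T_0$ and proves (1).

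\subsection{The trapped waves}
Fix $j$ and write $h=h_j$ and $r=r_j$. Let $f\in\Con^\infty_c(-\frac12,\frac12)$ be real and nonzero. In coordinates centered at $V_i$, consider the beams
\[
B_k^\pm(x)=\beta_k^{-1/2}f\Big(\frac{x_1\mp x_2\alpha_k/\beta_k-4r}r\Big)e^{id_k^\pm\cdot x/h}.
\]
Their envelopes are constant in the direction of propagation, so $(h^2\Delta+1)B_k^\pm=O(h^2/r^2)$.

Continue $B_k^+$ from $V_i$ along its chain by odd reflection in each mirror. This gives the Dirichlet condition on the mirrors exactly. A reflection reverses the signed transverse coordinate. After three reflections the beam is therefore a multiple of the beam $B_k^-$ at $V_{i+1}$, and the factor has modulus one.

\emph{Amplitudes.} Let $a^{(i)},b^{(i)}\in\mathbb C^2$ denote the incoming and outgoing amplitudes at $V_i$. We set $b^{(i)}=S(\eps,\phi_{i,j})a^{(i)}$, and we obtain $a^{(i+1)}$ from $b^{(i)}$ by the factors just found. Take $a^{(1)}=(a_1,0)$, with $|a_1|=1$ and with $a_1B_1^-$ real on the mirror at $Q_1$.

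For any $\phi_{1,j}$ one has $|b^{(1)}_2|=\sin\vartheta$. For $i\geq2$, choose $\phi_{i,j}$ so that the two terms of $b_2^{(i)}=S_{21}a^{(i)}_1+S_{22}a_2^{(i)}$ have the same argument. Since $S$ is unitary, induction gives
\[
|b_2^{(i)}|=\sin\vartheta\cos((i-1)\vartheta)+\cos\vartheta\sin((i-1)\vartheta)=\sin(i\vartheta).
\]
Hence $b_1^{(M)}=0$. As also $a_2^{(1)}=0$, the two beams that are missing from $\Net$ have zero amplitude. The argument of $b_2^{(M)}$ equals $-\phi_{1,j}$ plus a constant. We choose $\phi_{1,j}$ so that the last beam is real on the mirror at $Q_2$.

\emph{Gluing.} Let $\chi_1$ be smooth, zero on $(-\infty,1]$, and one on $[2,\infty)$. Let $W$ be given by Lemma~\ref{lem:grating} for $a^{(i)}$ and $\phi_{i,j}$. Near $V_i$ define
\begin{multline*}
U=\chi_1(x_2/h)\sum_{k=1,2}\big(a_k^{(i)}B_k^-+b_k^{(i)}B_k^+\big)\\
+\chi_0(x_2/r)\,f\Big(\frac{x_1-4r}r\Big)\big(W(x/h)-\chi_1(x_2/h)W^{\rm pr}(x/h)\big).
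\end{multline*}
Elsewhere let $U$ be the sum of the reflected beams. For $x_2\leq h$ one has $U=f((x_1-4r)/r)W(x/h)$, which vanishes on the grating. The taller gratings, of index $j'<j$, are not met by the beams. Indeed they have height $O(r_{j'}^3)$, whereas above them the beams are at height at least $cr_{j'}$.

Thus $U$ vanishes on $\dO$, except on the two end mirrors, where it is real. So $w_j=\Im U$ belongs to $H^1_0(\Omega)$. It is supported within $O(r)$ of $\Net$, and $\|w_j\|\geq cr^{1/2}$.

We now estimate $(h^2\Delta+1)U$. For $x_2\leq2h$, the envelopes of the beams differ from $f((x_1-4r)/r)$ by $O(h/r)$. The error is then $O(h/r)$ on a set of area $O(rh)$. For $x_2\geq2h$, the evanescent part contributes $O\big((h/r)e^{-x_2/h}\big)$ on a strip of width $O(r)$. The beams contribute $O(h^2/r^2)$ on a set of area $O(r)$. Since $r=h^{1/3}$,
\[
\|(h^2\Delta+1)w_j\|\leq Cr^{1/2}\big(h^{3/2}r^{-1}+h^2r^{-2}\big)\leq Ch^{7/6}\|w_j\| .
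\]
This proves (2), with $u_j=w_j/\|w_j\|$ and $j$ large.

By Duhamel's formula, the solution with data $(h_ju_j,0)$ differs from $h_j\cos(t/h_j)u_j$ by $O(Th_j^{1/6})$ in the energy norm on $(0,T)$. Its energy tends to $1/2$, while $u_j=0$ in $\omega$. This proves (3).

\emph{Higher dimensions.} For $d\geq3$ take the domain $\Omega\times(0,1)^{d-2}$, with coordinates $(x,x'')$. Observe on the complement of $(\overline\Omega\setminus\omega)\times[\frac14,\frac34]^{d-2}$. An elastic ray that avoids this region has constant $\dot x''$, which is small if the duration is long. Its planar projection is then an elastic ray run at a constant speed at least $1/2$, and so (1) holds with a larger $T_0$. For (2) and (3), multiply $u_j$ by a fixed smooth function of $x''$ supported in the inner cube. \qed

\appendix
\section{A kernel with singularities outside the domain}\label{sec:kernel}

Here we prove Lemma~\ref{lem:kernel}. Set $q=\eta^2+\zeta^2-1$. Let $a_0\in\Con_c^\infty$ be real, even in $\zeta$, and equal to $1$ near the unit circle. Let $a_1=s(\eta)\chi(\zeta)$, where
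\begin{itemize}
\item $s\in\Con_c^\infty(\R)$ is real, odd, and equal to $1$ near $[\sqrt3/2,1]$;
\item $\chi\in\Con_c^\infty(-\frac12,\frac12)$ is real, even, and equal to $1$ on $[-\frac14,\frac14]$.
\end{itemize}
After subtracting multiples of $a_0$ and $a_1$, the function $a$ vanishes on fixed neighborhoods of $(\pm1,0)$. A fixed partition of unity then splits it into a part that vanishes near the circle and two parts supported in $\{\pm\zeta\geq c\}$. We treat the pieces separately.

It suffices to bound $K$ by $C|y_1|^{-1/4}\langle y\rangle^{-N}$ in some sector $\mathcal C_{2\eps}$. Property (2) in $\mathcal C_\eps$ then follows from (1), by interior elliptic estimates on discs of radius $c\min(1,|y|)$. Note also that $k$ is real whenever $K(-y_1,0)=\overline{K(y_1,0)}$.

\emph{Away from the circle.} If $a$ vanishes near the circle, take $\hat K=a/q$. For $a_0$ take $\hat K=(a_0-1)/q$, a symbol of order $-2$; the Dirac mass that it produces lies at the origin, outside $\mathcal C_\eps$. In both cases $\hat K$ is real, so $k$ is real, and (1)--(3) hold.

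\emph{Transverse directions.} If $a$ is supported in $\{\pm\zeta\geq c\}$, take
\[
\hat K=\frac a{q\mp i0}=\pm i\int_0^\infty e^{\mp i\tau q}a\,d\tau .
\]
The phase in the resulting integral for $K(y)$ has gradient $y\mp2\tau(\eta,\zeta)$. For small $\eps$ and $y\in\mathcal C_{2\eps}$, its length is at least $c'(|y|+\tau)$. Integration by parts gives rapid decay. Property (3) follows from $k=\frac1{2\pi}\int\hat K\,d\zeta$ and $\Im\hat K=\pm\pi a\,\delta(q)$.

\emph{Separating the two glancing directions.} It remains to treat $a_1$. Let $\lambda(\zeta)=(1-\zeta^2)^{1/2}$ be the branch that is holomorphic in $\{\Im\zeta<0\}$ with $\lambda(0)=1$, extended continuously to the real axis. By the Paley--Wiener theorem, the inverse Fourier transform of $\eta/\lambda(\zeta)$ is supported in $\{y_1=0,\ y_2\geq0\}$, which does not meet $\mathcal C_\eps$. Since $q=\eta^2-\lambda^2$, the function
\[
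\hat K_1=\chi(\zeta)\,\frac{s(\eta)-\eta/\lambda(\zeta)}q
\]
is real and smooth. It is a symbol of order $-1$ in $\eta$, compactly supported in $\zeta$. Hence $K_1$ satisfies the required bound. Next set
\[
K_2(y)=\frac{i\sgn y_1}{4\pi}\int_\R\frac{1-\chi(\zeta)}{\lambda(\zeta)}\,e^{i(\zeta y_2+\sgn(\zeta)\lambda(\zeta)|y_1|)}\,d\zeta .
\]
One has $(-\partial_1^2-\lambda^2)\big(\frac i2\sgn(y_1)e^{\pm i\lambda|y_1|}\big)=D_1\delta$. So $(-\Delta-1)K_2$ has Fourier transform $(1-\chi)\eta/\lambda$. For $K=K_1-K_2$, the transform of $(-\Delta-1)K$ is thus $a_1-\eta/\lambda$, which gives (1).

Since $\lambda(-\zeta)=\overline{\lambda(\zeta)}$ for real $\zeta$, one has $K_2=\frac i{2\pi}\sgn(y_1)\Re J$, where
\[
J(y)=\int_0^\infty\frac{1-\chi(\zeta)}{\lambda(\zeta)}\,e^{i\Psi}d\zeta,\qquad\Psi=\zeta y_2+\lambda(\zeta)|y_1| .
\]
Thus $K_2$ is purely imaginary and odd in $y_1$. It follows that $k$ is real, which is (3) because $a_1$ is even in $\zeta$.

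Finally we bound $J$ for $y\in\mathcal C_{1/10}$ with $y_1\neq0$. In the region $\Re\zeta\geq\frac12$, $0\leq-\Im\zeta\leq\Re\zeta$, one has $\Re\lambda\,\Im\lambda=\Re\zeta\,|\Im\zeta|$ and $|\lambda|\leq3\Re\zeta$. Hence $\Im\lambda\geq|\Im\zeta|/3$ and
\[
\Im\Psi\geq c\,|\Im\zeta|\,|y| .
\]
We may therefore move the contour to $\zeta=\tau-i\rho(\tau)$, where $\rho$ is smooth, $\rho=0$ on $[0,\frac12]$, $0<\rho\leq\tau$ for $\tau>\frac12$, and $\rho=\tau$ for $\tau\geq2$.

On $[\frac14,\frac12]$ one has $\zeta/\lambda\geq\frac14$, so that $|\partial_\zeta\Psi|=\big|y_2-|y_1|\zeta/\lambda\big|\geq c|y|$. This persists on the contour slightly beyond $\tau=\frac12$. Integration by parts shows that this portion, smoothly cut off, contributes $O(\langle y\rangle^{-N})$. The rest is bounded by $C\int_{1/2}^\infty e^{-c\tau|y|}d\tau/\tau$. This decays exponentially for large $|y|$ and is $O(|\log|y||)$ near the origin, which completes the proof. \qed

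\end{document}
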